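\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\newcommand{\Pp}{\mathsf P}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\1}{\mathbf 1}

\title[Gaussian Lower Tails for Separately Convex Functions]{Gaussian Lower Tails for Separately Convex Functions and the Sharp One-Sided Bounded Differences Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ have independent coordinates in $[0,1]$, and let $f$ be $1$-Lipschitz
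and convex in each coordinate separately. Ledoux proved that $f(X)$ has a
Gaussian upper tail. We prove that the lower tail is Gaussian as well. More
generally, on an arbitrary product space, the one-sided condition
\[
 \sum_{i=1}^n\Big(f(x)-\inf_z f(x_1,\ldots,x_{i-1},z,x_{i+1},\ldots,x_n)\Big)^2\le1
 \qquad\text{for all }x
\]
implies
\[
 \Pp\{f\le\E f-t\}\le e^{-t^2/4},\qquad t\ge0.
\]
The constant $1/4$ is optimal. The previous exponent was of order $t\log t$.
The argument rests on a coupling in which relative entropy pays for two costs
together: a Hamming distance, and a conditional displacement measured along a
path. We also obtain a Gaussian enlargement inequality for a distance that can
be much larger than Talagrand's convex distance, and the optimal rate for
separately convex functions of subgaussian variables.
\end{abstract}

\maketitle

\section{Introduction}

There are two standard routes to dimension-free Gaussian concentration beyond
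the bounded differences inequality; both are described in \cite{BLM}. The first
goes through Talagrand's convex distance \cite{Talagrand} or Marton's coupling
\cite{Marton,Samson}. It applies when there are weights $\alpha_i(x)\ge0$ with
$\sum_i\alpha_i(x)^2\le v$ such that
\begin{equation}\label{eq:global}
 f(x)-f(y)\le\sum_{i=1}^n\alpha_i(x)\1_{\{x_i\ne y_i\}}
 \qquad\text{for all }x,y,
\end{equation}
and it bounds both tails of $f$. The second is Ledoux's entropy method
\cite{Ledoux}. It requires \eqref{eq:global} only when $x$ and $y$ differ in one
coordinate. Writing $x^{i,z}$ for the point $x$ with $x_i$ replaced by $z$, this
is the condition
\begin{equation}\label{eq:local}
 \Gamma f(x):=\sum_{i=1}^n\Big(f(x)-\inf_zf(x^{i,z})\Big)^2\le v
 \qquad\text{for all }x.
\end{equation}
For every product measure, \eqref{eq:local} implies
\begin{equation}\label{eq:upper}
 \Pp\{f\ge\E f+t\}\le e^{-t^2/(2v)},\qquad t\ge0;
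\end{equation}
see \cite[Theorem~6.7]{BLM}.

Lipschitz functions on $[0,1]^n$ illustrate the difference. A convex one
satisfies \eqref{eq:global}. A separately convex one, such as the norm of a
vector-valued multiaffine polynomial, satisfies \eqref{eq:local}, and
\eqref{eq:upper} is then Ledoux's theorem \cite{Ledoux}. Neither separate
convexity nor \eqref{eq:local} survives the change $f\mapsto-f$, so the argument
does not reach deviations below the mean. As far as we know, it has remained
open since \cite{Ledoux} whether these deviations have a dimension-free
Gaussian bound. We show that they do.

The strongest earlier estimate that we know under \eqref{eq:local} is due to
Maurer \cite{Maurer}. For $v=1$ it reads
\[
 \Pp\{f\le\E f-t\}\le\exp\big[-(1+t)\log(1+t)+t\big].
\]
The moment inequalities of Boucheron, Bousquet, Lugosi and Massart \cite{BBLM}
have a similar feature: their bound for the $m$th moment of the lower deviation
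contains $m$ times the largest increment of $f$. The lower-tail bounds for
weakly self-bounding functions in \cite{Maurer,BLMself} assume bounded
increments. Sharp moment estimates are known for scalar chaoses
\cite{AL,Meller}, but they rely on the polynomial structure.

Our starting point is a recent idea of Hu \cite{Hu}. He studies
$x\mapsto f(x^{\otimes k})$, which need not be convex even when $f$ is. He
converts relative entropy into one coupling with two bounds, one on the
conditional displacement and one on the total distance moved. The first bound
pays for the linear part of the change of the function, and the second pays for
the part that convexity does not control. We use the same division of labor.
However, Hu's distance bound at entropy $H$ is $\sqrt{nH}+H$, which is optimal
for a coupling of the two given laws and depends on $n$. To remove this
dependence we charge the distance only on an initial part of the coupling.

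The deterministic reason why a distance bound helps is that \eqref{eq:local}
forces
\begin{equation}\label{eq:intro-holder}
 \abs{f(x)-f(y)}\le2\sqrt{v\,d(x,y)},
\end{equation}
where $d$ is the Hamming distance. One coordinate may change $f$ by $\sqrt v$,
but $H$ coordinates change it by at most $2\sqrt{vH}$. A Hamming distance of
order $H$ is therefore affordable at the Gaussian scale.

The coupling has two parts. Given a law $Q$ with $H=D(Q\Vert\Pp)$, we first
move to a law $R$ whose density changes by at most a factor $e$ between
neighboring points. If $H_0$ is the mean Hamming distance moved and
$H_1=D(R\Vert\Pp)$, then
\begin{equation}\label{eq:intro-budget}
 H_0+H_1\le H.
\end{equation}
We then move from $R$ to $\Pp$ one coordinate at a time. The bound on the
density ratios lets us control the displacement conditionally on the point
being entered, which is where \eqref{eq:local} gives information about an
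increase of $f$. The two parts change the mean of $f$ by at most
\[
 2\sqrt{vH_0}+2\sqrt{(e-1)vH_1}\le2\sqrt{evH}.
\]
This gives the lower tail $\exp(-t^2/(4ev))$. Letting the ratio bound vary
continuously removes the factor $e$. A binomial example shows that the
remaining constant $4$ cannot be lowered to the constant $2$ of
\eqref{eq:upper}, or lowered at all.

Several auxiliary ideas are borrowed. The first part of the coupling is a
minimizing step in the manner of Jordan, Kinderlehrer and Otto \cite{JKO}.
Passing to densities with bounded ratios is a device of Tikhomirov and Youssef
\cite{TY}. The second part follows the heat-flow argument of Otto and Villani
\cite{OV}, which was carried to finite spaces by Erbar and Maas \cite{EM}. For
the optimal constant we adapt the Hamilton--Jacobi method of Bobkov, Gentil and
Ledoux \cite{BGL}; a different version of it on graphs appears in \cite{Shu}.

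\section{Main results}

Let $\Pp=\mu_1\otimes\cdots\otimes\mu_n$ be a product probability measure on
$\Omega=\Omega_1\times\cdots\times\Omega_n$, and let $\E$ denote its
expectation. Put $a_+=\max(a,0)$ and $d(x,y)=\#\{i:x_i\ne y_i\}$. For a bounded
measurable $f:\Omega\to\R$, define
\begin{align*}
 \nabla_if(x)&=f(x)-\inf_{z\in\Omega_i}f(x^{i,z}),
 \qquad \Gamma f=\sum_{i=1}^n(\nabla_if)^2,\\
 Vf(x)&=\sum_{i=1}^n\int\big(f(x)-f(x^{i,z})\big)_+^2\,d\mu_i(z),\\
 \omega_f(m)&=\sup\{\abs{f(x)-f(y)}:d(x,y)\le m\}.
\end{align*}
The function $Vf$ is the one-sided Efron--Stein variance, and
$Vf\le\Gamma f$. On $\R^n$, Lipschitz constants refer to the Euclidean norm
$\norm{\cdot}$. We write
$\norm{\xi}_{\psi_2}=\inf\{K>0:\E e^{\xi^2/K^2}\le2\}$.

\begin{theorem}\label{thm:main}
Let $f:\Omega\to\R$ be bounded and measurable. Assume that
\[
 \Gamma f(x)\le af(x)+b\qquad\text{for all }x\in\Omega,
\]
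where $a\ge0$ and $b\in\R$, and put $v=a\E f+b$. Then
\begin{equation}\label{eq:main-mgf}
 \log\E e^{-\lambda(f-\E f)}\le\frac{v\lambda^2}{1+a\lambda},
 \qquad\lambda\ge0.
\end{equation}
In particular, if $v>0$, then
\begin{equation}\label{eq:main-tail}
 \Pp\{f\le\E f-t\}\le e^{-t^2/(4v)},\qquad t\ge0.
\end{equation}
\end{theorem}

Condition \eqref{eq:local} is the case $a=0$. The case $a>0$ covers weakly
self-bounding functions, with no separate assumption on their increments.

A function is \emph{separately convex} if it is convex in each variable when
the others are held fixed.

\begin{theorem}\label{thm:convex}
Let $X=(X_1,\ldots,X_n)$ have independent coordinates, and let $L>0$.
\begin{enumerate}
\item If $X\in[0,1]^n$ and $f:[0,1]^n\to\R$ is separately convex and
$L$-Lipschitz, then
\[
 \Pp\{f(X)\le\E f(X)-t\}\le e^{-t^2/(4L^2)},\qquad t\ge0.
\]
\item If $\norm{X_i}_{\psi_2}\le K$ for all $i$ and $f:\R^n\to\R$ is separately
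convex and $L$-Lipschitz, then, for $u>0$,
\[
 \Pp\left\{\abs{f(X)-\E f(X)}>11KL\sqrt{u\log\left(e+\frac nu\right)}\right\}
 \le3e^{-u}.
\]
\end{enumerate}
\end{theorem}

For convex $f$, the rate in the second part is due to Huang and Tikhomirov
\cite[Theorem~1.3]{HT}, who also showed that the logarithm is needed
\cite[Proposition~1.4]{HT}.

The two costs of the coupling appear as separate terms in the next estimate,
which holds for every bounded function.

\begin{theorem}\label{thm:two-cost}
Let $f:\Omega\to\R$ be bounded and measurable. For every integer $m\ge1$,
\begin{equation}\label{eq:two-cost}
 \Pp\left\{\abs{f-\E f}>2\omega_f(m)+5\sqrt{m\norm{Vf}_{L_m}}\right\}\le2e^{-m}.
\end{equation}
\end{theorem}

Bernstein-type bounds have $m\,\omega_f(1)$ in place of $\omega_f(m)$. For a
$1$-Lipschitz function on $[0,1]^n$, the former can be $m$, while the latter is
at most $\sqrt m$.

Theorem~\ref{thm:main} has an isoperimetric form. For nonempty
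$A\subset\Omega$, Talagrand's convex distance is
\[
 d_T(x,A)=\sup_{\alpha\in\R_+^n,\ \norm\alpha\le1}\ \inf_{y\in A}\
 \sum_i\alpha_i\1_{\{x_i\ne y_i\}}.
\]
We compare it with
\[
 \rho(x,A)=\sup\{g(x):g\le0\text{ on }A,\ \Gamma g\le1\text{ on }\Omega\}.
\]

\begin{corollary}\label{cor:distance}
Let $\Omega$ be finite and $\Pp(A)>0$. Then $\rho(\cdot,A)\ge d_T(\cdot,A)$, and
\[
 \E\rho(\cdot,A)\le2\sqrt{\log\frac1{\Pp(A)}},
 \qquad
 \Pp(A)\,\Pp\{\rho(\cdot,A)\ge t\}\le e^{-t^2/6}\quad(t\ge0).
\]
\end{corollary}

The last theorem shows that the constant in \eqref{eq:main-tail} is optimal,
and that $\rho$ is not controlled by the convex distance.

\begin{theorem}\label{thm:lower}
\leavevmode
\begin{enumerate}
\item For every $c>1/4$ and $C>0$, there are a product measure on some
$\{0,1\}^n$, a function $f$ with $\Gamma f\le1$, and $t>0$ such that
$\Pp\{f\le\E f-t\}>Ce^{-ct^2}$.
\item For every integer $m\ge2$, there is a set $A\subset\{0,1\}^{m^2}$ such that
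\[
 d_T(0,A)\le1,\qquad\rho(0,A)\ge\frac{m-1}{\sqrt m}.
\]
\end{enumerate}
\end{theorem}

\section{Couplings for product measures}\label{sec:coupling}

In this section $\Omega$ is finite and every point has positive probability. We
construct the two parts of the coupling in turn and then join them.

Write $x\sim x'$ if $d(x,x')=1$. If the two points differ in coordinate $i$, put
\[
 c(x,x')=\Pp(x)\mu_i(x_i').
\]
Then $c(x,x')=c(x',x)$. Sums over $x\sim x'$ run over ordered pairs. Let $\E_i$
denote integration in the $i$th coordinate. For $g\ge0$, put
$\Ent(g)=\E(g\log g)-\E g\log\E g$, and define $\Ent_i$ in the same way using
$\E_i$. If $Q=q\Pp$ is a probability measure, then $D(Q\Vert\Pp)=\Ent(q)$. We
shall use the subadditivity of entropy \cite[Chapter~4]{BLM}:
\begin{equation}\label{eq:subadd}
 \Ent(g)\le\sum_{i=1}^n\E\Ent_i(g).
\end{equation}

The first lemma removes all large density ratios. The distance moved is paid
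for by the entropy lost.

\begin{lemma}\label{lem:first}
Let $Q=q\Pp$ be a probability measure. There are a probability measure
$R=r\Pp$ with $r>0$ and a coupling $(Y,Z)$ of $Q$ and $R$ such that
\begin{align}
 \E\,d(Y,Z)+D(R\Vert\Pp)&\le D(Q\Vert\Pp),\label{eq:first-budget}\\
 r(x')&\le e\,r(x)\qquad\text{whenever }x\sim x',\label{eq:ratio}\\
 \max r&\le\max q.\label{eq:first-max}
\end{align}
\end{lemma}

\begin{proof}
Among the probability measures $\pi$ on $\Omega\times\Omega$ with first marginal
$Q$, choose one that minimizes
\[
 \mathcal F(\pi)=\sum_{y,z}d(y,z)\pi(y,z)+D(\pi_2\Vert\Pp),
\]
where $\pi_2$ is the second marginal. A minimizer exists by compactness. Let
$(Y,Z)$ have law $\pi$, and put $R=\pi_2$. Comparison with the diagonal coupling
gives \eqref{eq:first-budget}.

Suppose that $\pi(y,z)>0$, and let $z'\ne z$. Move mass $\varepsilon$ from
$(y,z)$ to $(y,z')$. If $r(z')=0$, then $\mathcal F$ changes by
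$\varepsilon\log\varepsilon+O(\varepsilon)$, which is negative for small
$\varepsilon$. Hence $r>0$ everywhere. Differentiating at $\varepsilon=0$, we get
\begin{equation}\label{eq:first-order}
 d(y,z)+\log r(z)\le d(y,z')+\log r(z')
 \qquad\text{if }\pi(y,z)>0,\ z'\in\Omega.
\end{equation}
Every $z$ has $\pi(y,z)>0$ for some $y$. The triangle inequality therefore gives
$\log r(z)-\log r(z')\le d(z,z')$, and \eqref{eq:ratio} follows.

Finally, let $z$ maximize $r$. If $\pi(y,z)>0$, then \eqref{eq:first-order} with
$z'=y$ forces $y=z$. Thus $R(z)=\pi(z,z)\le Q(z)$, which proves
\eqref{eq:first-max}.
\end{proof}

For the second part, let $r$ be a positive probability density and put
\[
 r_s=\prod_{i=1}^n\big(e^{-s}I+(1-e^{-s})\E_i\big)r,
 \qquad R_s=r_s\Pp,\qquad s\ge0.
\]
Then $R_s\to\Pp$ as $s\to\infty$, $\max r_s\le\max r$, and
\begin{equation}\label{eq:heat}
 \partial_sR_s(x)=\sum_{x':\,x'\sim x}c(x,x')\big(r_s(x')-r_s(x)\big).
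\end{equation}
As in a maximal coupling, we cancel the mass exchanged in opposite directions
and move only the excess. For $x\sim x'$, define
\[
 \beta_s(x,x')=\left(\frac{r_s(x')}{r_s(x)}-1\right)_+,
 \qquad
 J_s(x',x)=c(x,x')\,r_s(x)\,\beta_s(x,x').
\]
Equation \eqref{eq:heat} becomes
\begin{equation}\label{eq:flow}
 \partial_sR_s(x)=\sum_{x':\,x'\sim x}\big[J_s(x',x)-J_s(x,x')\big].
\end{equation}
So $R_s$ is the law at time $s$ of the Markov process $(Z_s)$ that starts from
$R_0$ and jumps from $x'$ to $x$ at rate $J_s(x',x)/R_s(x')$. Conditionally on
$Z_s=x$, the rate of having just arrived from $x^{i,z}$ is
$\mu_i(z)\beta_s(x,x^{i,z})$. We measure this conditional displacement by
\begin{equation}\label{eq:W}
 W_s=\Big(\sum_{x\sim x'}c(x,x')\,r_s(x)\,\beta_s(x,x')^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:second}
If $r$ satisfies \eqref{eq:ratio}, then
\[
 \int_0^\infty W_s\,ds\le2\sqrt{(e-1)D(R_0\Vert\Pp)}.
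\]
\end{lemma}

\begin{proof}
The positive functions that satisfy \eqref{eq:ratio} form a convex set, and
each $\E_i$ maps this set into itself. Hence every $r_s$ satisfies
\eqref{eq:ratio}. Put $h_s=D(R_s\Vert\Pp)$ and $I_s=-h_s'$. By \eqref{eq:flow},
\[
 I_s=\sum_{x\sim x'}c(x,x')\big(r_s(x')-r_s(x)\big)_+
 \log\frac{r_s(x')}{r_s(x)}.
\]
Concavity of the logarithm gives $\theta-1\le(e-1)\log\theta$ for
$1\le\theta\le e$. Taking $\theta=r_s(x')/r_s(x)$, we obtain
\begin{equation}\label{eq:W-I}
 W_s^2\le(e-1)I_s.
\end{equation}

Next, $\log\E_ir_s\ge\E_i\log r_s$ by Jensen's inequality. Together with
\eqref{eq:subadd} and $\partial_sr_s=\sum_i(\E_ir_s-r_s)$, this yields
\[
 h_s\le\sum_i\E\big[(r_s-\E_ir_s)\log r_s\big]=I_s.
\]
As long as $h_s>0$, it follows that
\[
 \sqrt{I_s}\le\frac{I_s}{\sqrt{h_s}}=-2\frac{d}{ds}\sqrt{h_s}.
\]
Once $h_s=0$, the density is constant and $W_s=0$. Integrating and using
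\eqref{eq:W-I} proves the lemma.
\end{proof}

Start the process $(Z_s)$ from the point $Z$ of Lemma~\ref{lem:first}. The two
lemmas then give the following statement.

\begin{theorem}\label{thm:coupling}
Let $Q=q\Pp$ be a probability measure. There are $Y\sim Q$, a process $(Z_s)$ as
above with laws $R_s=r_s\Pp\to\Pp$, and numbers $H_0,H_1\ge0$ with
$H_0+H_1\le D(Q\Vert\Pp)$, such that
\[
 \E\,d(Y,Z_0)=H_0,
 \qquad
 \int_0^\infty W_s\,ds\le2\sqrt{(e-1)H_1},
 \qquad
 \sup_s\max r_s\le\max q.
\]
\end{theorem}

\section{Estimates from one-sided differences}

We now bound the change of $f$ on each part of the coupling. The first two
lemmas do not require $\Omega$ to be finite.

\begin{lemma}\label{lem:holder}
If $\Gamma f\le v$ on $\Omega$, then $\omega_f(m)\le2\sqrt{vm}$ for every integer
$m\ge0$.
\end{lemma}

\begin{proof}
Let $d(x,y)=j\ge1$. Summing over the $j$ coordinates in which $x$ and $y$ differ,
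\[
 \sum_{i:\,x_i\ne y_i}\big(f(x)-f(x^{i,y_i})\big)_+^2\le v.
\]
For one of them, $f(x)\le f(x^{i,y_i})+\sqrt{v/j}$, and $d(x^{i,y_i},y)=j-1$. By
induction,
\[
 f(x)-f(y)\le\sqrt v\sum_{l=1}^jl^{-1/2}\le2\sqrt{vj}.
\]
The same holds with $x$ and $y$ interchanged.
\end{proof}

The next observation is from \cite{Ledoux}. We include the approximation step,
since $f$ is not assumed to be smooth.

\begin{lemma}\label{lem:separate}
If $f:[0,1]^n\to\R$ is separately convex and $L$-Lipschitz, then
$\Gamma f\le L^2$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth probability density supported in $[-1/2,1/2]^n$. For
$0<\varepsilon<1/2$, put
\[
 f_\varepsilon(x)=\int f\big((1-2\varepsilon)x+\varepsilon(1,\ldots,1)
 +\varepsilon y\big)\varphi(y)\,dy.
\]
This function is smooth near $[0,1]^n$, separately convex, and $L$-Lipschitz.
For $z\in[0,1]$,
\[
 f_\varepsilon(x)-f_\varepsilon(x^{i,z})
 \le\partial_if_\varepsilon(x)(x_i-z)\le\abs{\partial_if_\varepsilon(x)}.
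\]
Hence $\Gamma f_\varepsilon\le L^2$. Since $f_\varepsilon\to f$ uniformly as
$\varepsilon\to0$, the bound passes to $f$.
\end{proof}

On the second part of the coupling only one coordinate changes at a time, so
no comparison of distant points is needed.

\begin{lemma}\label{lem:derivative}
In the setting of Section~\ref{sec:coupling}, every $f:\Omega\to\R$ satisfies
\[
 \abs{\frac d{ds}\E_{R_s}f}\le W_s\big(\E_{R_s}Vf\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:flow},
\[
 \frac d{ds}\E_{R_s}f
 =\sum_{x\sim x'}c(x,x')r_s(x)\beta_s(x,x')\big(f(x)-f(x')\big).
\]
Also,
\[
 \E_{R_s}Vf=\sum_{x\sim x'}c(x,x')r_s(x)\big(f(x)-f(x')\big)_+^2.
\]
The upper bound on the derivative follows from Cauchy--Schwarz and
\eqref{eq:W}. In the same way,
\[
 -\frac d{ds}\E_{R_s}f\le W_s
 \Big(\sum_{x\sim x',\ \beta_s(x,x')>0}c(x,x')r_s(x)
 \big(f(x')-f(x)\big)_+^2\Big)^{1/2}.
\]
In the last sum $r_s(x)\le r_s(x')$. Since $c$ is symmetric, that sum is at most
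$\E_{R_s}Vf$.
\end{proof}

\section{Proof of the concentration bounds}

We first reduce the problem to finite spaces. We then apply the coupling to the
law of $\Pp$ conditioned on a level set of $f$.

\begin{lemma}\label{lem:finite}
It suffices to prove \eqref{eq:main-mgf} and \eqref{eq:two-cost} when $\Omega$ is
finite and every point has positive probability.
\end{lemma}

\begin{proof}
Take independent samples $\xi_{i,1},\ldots,\xi_{i,N}$ from each $\mu_i$. For
$k\in\{1,\ldots,N\}^n$, put
\[
 \xi_k=(\xi_{1,k_1},\ldots,\xi_{n,k_n}),\qquad f_N(k)=f(\xi_k).
\]
Give $\{1,\ldots,N\}^n$ the uniform measure. We have
$\Gamma f_N(k)\le\Gamma f(\xi_k)$ and $\omega_{f_N}\le\omega_f$.

If $k_i\ne k_i'$ for all $i$, then $\xi_k$ and $\xi_{k'}$ are independent. Hence,
for every bounded measurable $F$, the average $N^{-n}\sum_kF(\xi_k)$ has mean
$\E F$ and variance at most $n\sup F^2/N$. It converges to $\E F$ in probability
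as $N\to\infty$. Taking $F=f$ and $F=e^{-\lambda f}$ transfers
\eqref{eq:main-mgf} from $f_N$ to $f$.

Conditionally on $\xi_k$, the $i$th term of $Vf_N(k)$ is $1/N$ times a sum of
$N-1$ independent bounded variables, each with mean equal to the $i$th term of
$Vf(\xi_k)$. Thus $\E\abs{Vf_N(k)-Vf(\xi_k)}\to0$ uniformly in $k$. All these
quantities are uniformly bounded, so
$\norm{Vf_N}_{L_m}\to\norm{Vf}_{L_m}$ in probability.

Let $T$ be the threshold in \eqref{eq:two-cost}, and let $\varepsilon>0$. With
probability tending to one, the finite case shows that
$\abs{f(\xi_k)-\E f}>T+\varepsilon$ for at most a fraction $2e^{-m}$ of the
indices $k$. This fraction converges to $\Pp\{\abs{f-\E f}>T+\varepsilon\}$. Let
$\varepsilon\to0$.
\end{proof}

Let $\Omega$ be finite from now on, and let $Q$ be a probability measure on it.
Theorem~\ref{thm:coupling} and Lemma~\ref{lem:derivative} give
\begin{equation}\label{eq:master}
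 \abs{\E f-\E_Qf}\le\E\,\omega_f\big(d(Y,Z_0)\big)
 +2\sqrt{(e-1)H_1}\,\sup_{s\ge0}\big(\E_{R_s}Vf\big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:two-cost}]
Let $T$ be the threshold in \eqref{eq:two-cost}, and let $A$ be either of the
sets $\{f<\E f-T\}$ and $\{f>\E f+T\}$. Suppose that $\Pp(A)>e^{-m}$, and take
$Q=\Pp(\,\cdot\mid A)$. Then
\[
 \abs{\E f-\E_Qf}>T,\qquad D(Q\Vert\Pp)\le m,\qquad\max q\le e^m.
\]

Changing coordinates in groups of at most $m$ shows that
$\omega_f(j)\le(1+j/m)\omega_f(m)$. Since $H_0\le m$, the first term in
\eqref{eq:master} is at most $2\omega_f(m)$. For the second term, Jensen's
inequality and $r_s\le e^m$ give
\[
 \E_{R_s}Vf\le\big(\E[r_s(Vf)^m]\big)^{1/m}\le e\norm{Vf}_{L_m}.
\]
As $H_1\le m$ and $2\sqrt{e(e-1)}<5$, the right side of \eqref{eq:master} is at
most $T$. This contradiction shows that each of the two sets has probability at
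most $e^{-m}$.
\end{proof}

By Lemma~\ref{lem:holder}, Theorem~\ref{thm:two-cost} already gives Gaussian
bounds for both tails under \eqref{eq:local}. The common budget
\eqref{eq:intro-budget} gives a better constant.

\begin{corollary}\label{cor:4e}
Let $\Omega$ be finite, and let $\Gamma f\le v$ with $v>0$. Then
\[
 \abs{\E f-\E_Qf}\le2\sqrt{ev\,D(Q\Vert\Pp)}
\]
for every $Q$, and $\Pp\{f\le\E f-t\}\le e^{-t^2/(4ev)}$ for $t\ge0$.
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:holder} and Jensen's inequality in the first term of
\eqref{eq:master}, and $Vf\le v$ in the second. By Cauchy--Schwarz,
\[
 \abs{\E f-\E_Qf}\le2\sqrt{vH_0}+2\sqrt{(e-1)vH_1}\le2\sqrt{ev(H_0+H_1)}.
\]
For the tail bound, let $Q$ be $\Pp$ conditioned on $\{f\le\E f-t\}$, if this set
is nonempty.
\end{proof}

\section{The optimal constant and subgaussian coordinates}

The extra factor in Corollary~\ref{cor:4e} comes from using a single bound on
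the density ratios. We now use the bound $e^\delta$ and let $\delta$ run through
$(0,\infty)$. It is convenient to do this on the dual side, by regularizing the
function instead of the measure. Afterwards we deduce
Theorem~\ref{thm:convex} and Corollary~\ref{cor:distance}.

Let $\Omega$ be finite. Consider the system of ordinary differential equations
\begin{equation}\label{eq:HJ}
 \partial_\tau u_\tau(x)=-\tfrac12\Gamma u_\tau(x),\qquad u_0=f.
\end{equation}
The right side is locally Lipschitz on $\R^\Omega$, so there is a unique local
$C^1$ solution. The third assertion of the next lemma takes over the role of
\eqref{eq:ratio}. It is a discrete analogue of Oleinik's one-sided estimate.

\begin{lemma}\label{lem:HJ}
\leavevmode
\begin{enumerate}
\item If $g_\tau$ is $C^1$ in $\tau$, $g_0\le f$, and
$\partial_\tau g_\tau\le-\frac12\Gamma g_\tau$, then $g_\tau\le u_\tau$.
\item The solution of \eqref{eq:HJ} exists for all $\tau\ge0$.
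\item For every $i$ and $\tau>0$, we have $\nabla_iu_\tau\le2/\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maximum of finitely many $C^1$ functions is locally Lipschitz, and its right
derivative is the derivative of one of the maximizing functions. We use this
fact twice.

If $x$ maximizes $g_\tau-u_\tau$, then
$g_\tau(x)-g_\tau(y)\ge u_\tau(x)-u_\tau(y)$ for all $y$. Hence
$\Gamma g_\tau(x)\ge\Gamma u_\tau(x)$, and $\partial_\tau(g_\tau-u_\tau)(x)\le0$.
Thus $\max(g_\tau-u_\tau)$ is nonincreasing, which proves (1). Taking
$g_\tau=\min f$ gives $\min f\le u_\tau\le f$. The solution stays bounded, and
(2) follows.

For (3), fix $i$ and put
\[
 \Delta(\tau)=\max_{x,z}\big[u_\tau(x)-u_\tau(x^{i,z})\big]\ge0.
\]
Let $x$ and $x'=x^{i,z}$ be any maximizing pair. Then $x'$ minimizes $u_\tau$
over the $i$th coordinate, so
\[
 \nabla_iu_\tau(x)=\Delta(\tau),\qquad\nabla_iu_\tau(x')=0.
\]
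Let $j\ne i$ and $w\in\Omega_j$. The points $x^{j,w}$ and $(x')^{j,w}$ also agree
outside coordinate $i$. Therefore
\[
 u_\tau(x^{j,w})-u_\tau\big((x')^{j,w}\big)\le u_\tau(x)-u_\tau(x').
\]
Rearranging and maximizing over $w$ gives
$\nabla_ju_\tau(x')\le\nabla_ju_\tau(x)$. Consequently,
\[
 \partial_\tau\big[u_\tau(x)-u_\tau(x')\big]
 =-\tfrac12\big[\Gamma u_\tau(x)-\Gamma u_\tau(x')\big]
 \le-\tfrac12\Delta(\tau)^2.
\]
So $\Delta$ is nonincreasing, and $(1/\Delta)'\ge1/2$ almost everywhere on the
interval where $\Delta>0$. This gives $\Delta(\tau)\le2/\tau$.
\end{proof}

Put $\psi(y)=e^y-1-y$. The following entropy bound is the one used by Maurer
\cite{Maurer}.

\begin{lemma}\label{lem:entropy}
Let $\lambda,\delta>0$, and suppose that $\lambda\nabla_iu\le\delta$ for all $i$.
Then
\[
 \Ent(e^{-\lambda u})\le\frac{\psi(\delta)}{\delta^2}\,\lambda^2\,
 \E\big[e^{-\lambda u}\Gamma u\big].
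\]
\end{lemma}

\begin{proof}
Let $g=e^{-\lambda u}$. For every $\gamma>0$ that does not depend on $x_i$,
\[
 \Ent_i(g)\le\E_i\big[g\log(g/\gamma)-g+\gamma\big],
\]
because the right side is minimized at $\gamma=\E_ig$. Choose
$\gamma=\max_zg(x^{i,z})=ge^{\lambda\nabla_iu}$. The right side becomes
$\E_i[g\,\psi(\lambda\nabla_iu)]$. Now use \eqref{eq:subadd} and the fact that
$\psi(y)/y^2$ is increasing on $(0,\infty)$.
\end{proof}

\begin{proposition}\label{prop:infconv}
For every $f:\Omega\to\R$ and $\lambda_0>0$,
\[
 \log\E e^{-\lambda_0f}\le-\lambda_0\,\E u_{2\lambda_0}.
\]
\end{proposition}

\begin{proof}
For $\delta>0$, put
\[
 \lambda=\lambda_0(1-e^{-\delta}),\qquad
 \tau=\frac{2\lambda}{\delta},\qquad
 F(\delta)=\frac1\lambda\log\E e^{-\lambda u_\tau}.
\]
Differentiation with respect to $\delta$ gives
\[
 \lambda'=\lambda_0e^{-\delta},
 \qquad
 \frac{\tau'}2=\lambda_0\frac{\delta e^{-\delta}-1+e^{-\delta}}{\delta^2}
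 =-\lambda'\frac{\psi(\delta)}{\delta^2}.
\]
By \eqref{eq:HJ},
\begin{align*}
 F'(\delta)\,\E e^{-\lambda u_\tau}
 &=\frac{\lambda'}{\lambda^2}\Ent(e^{-\lambda u_\tau})
 +\frac{\tau'}2\,\E\big[e^{-\lambda u_\tau}\Gamma u_\tau\big]\\
 &=\frac{\lambda'}{\lambda^2}\left(\Ent(e^{-\lambda u_\tau})
 -\frac{\psi(\delta)}{\delta^2}\lambda^2\,
 \E\big[e^{-\lambda u_\tau}\Gamma u_\tau\big]\right).
\end{align*}
Lemma~\ref{lem:HJ} gives $\lambda\nabla_iu_\tau\le2\lambda/\tau=\delta$. Hence
$F'\le0$ by Lemma~\ref{lem:entropy}.

As $\delta\to0$, we have $\lambda\to0$ and $\tau\to2\lambda_0$, so
$F(\delta)\to-\E u_{2\lambda_0}$. As $\delta\to\infty$, we have
$\lambda\to\lambda_0$ and $\tau\to0$, so
$F(\delta)\to\lambda_0^{-1}\log\E e^{-\lambda_0f}$. Comparing the two limits
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:finite}, we may assume that $\Omega$ is finite. Put
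\[
 g_\tau=\frac{f-b\tau/2}{1+a\tau/2}.
\]
Then $g_0=f$, and
\[
 \partial_\tau g_\tau=-\frac{af+b}{2(1+a\tau/2)^2}
 \le-\frac{\Gamma f}{2(1+a\tau/2)^2}=-\tfrac12\Gamma g_\tau.
\]
Thus $u_\tau\ge g_\tau$ by Lemma~\ref{lem:HJ}. For $\lambda>0$,
Proposition~\ref{prop:infconv} gives
\[
 \log\E e^{-\lambda(f-\E f)}
 \le\lambda\E f-\lambda\frac{\E f-b\lambda}{1+a\lambda}
 =\frac{v\lambda^2}{1+a\lambda}.
\]
The right side is at most $v\lambda^2$. Markov's inequality with
$\lambda=t/(2v)$ yields \eqref{eq:main-tail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Part (1) follows from Lemma~\ref{lem:separate} and Theorem~\ref{thm:main} with
$a=0$ and $b=L^2$.

For part (2), put $B=K\sqrt{2\log(e+n/u)}$, and let $\bar X$ be the nearest point
to $X$ in $[-B,B]^n$. Its coordinates are independent. After rescaling
Lemma~\ref{lem:separate}, we have $\Gamma f\le4B^2L^2$ on this cube. By
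\eqref{eq:upper} and \eqref{eq:main-tail},
\begin{equation}\label{eq:truncated}
 \Pp\big\{\abs{f(\bar X)-\E f(\bar X)}>4BL\sqrt u\big\}\le2e^{-u}.
\end{equation}

It remains to control the distance between $X$ and $\bar X$. For each $i$,
\begin{align*}
 \E e^{(X_i-\bar X_i)^2/(2K^2)}
 &\le1+\E\big[e^{X_i^2/(2K^2)}\1_{\{\abs{X_i}>B\}}\big]\\
 &\le1+2e^{-B^2/(2K^2)}\le1+\frac{2u}n.
\end{align*}
Hence $\E\exp(\lVert X-\bar X\rVert^2/(2K^2))\le e^{2u}$. The inequalities of
Jensen and Markov give
\[
 \E\lVert X-\bar X\rVert\le2K\sqrt u,
 \qquad
 \Pp\big\{\lVert X-\bar X\rVert>K\sqrt{6u}\big\}\le e^{-u}.
\]
Combine these bounds with \eqref{eq:truncated} and the Lipschitz property, and
note that $4\sqrt2+2+\sqrt6<11$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:distance}]
Write $\rho=\rho(\cdot,A)$. For $\alpha\in\R_+^n$ with $\norm\alpha\le1$, the
function
\[
 g(x)=\min_{y\in A}\sum_i\alpha_i\1_{\{x_i\ne y_i\}}
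\]
vanishes on $A$ and satisfies $\nabla_ig\le\alpha_i$. Hence
$\rho\ge d_T(\cdot,A)\ge0$, and $\rho=0$ on $A$.

By Lemma~\ref{lem:holder}, admissible functions are bounded above by $2\sqrt n$
and have oscillation at most $2\sqrt n$. By compactness, for each $x$ there is
an admissible $g$ with $g(x)=\rho(x)$. Since $g\le\rho$ everywhere,
$\Gamma\rho(x)\le\Gamma g(x)\le1$.

Put $M=\E\rho$. Theorem~\ref{thm:main} and \eqref{eq:upper} give
\[
 \Pp(A)\le e^{-M^2/4},\qquad\Pp\{\rho\ge t\}\le e^{-(t-M)_+^2/2}.
\]
Both assertions follow, because $M^2/4+(t-M)_+^2/2\ge t^2/6$.
\end{proof}

\section{Sharpness and optimality}

The two propositions below prove Theorem~\ref{thm:lower}.

\medskip
\noindent\textit{The constant in the lower tail.}

\begin{proposition}\label{prop:constant}
Let $n=k^3$ with $k\ge2$, and let $X_1,\ldots,X_n$ be independent Bernoulli
variables with mean $k^{-2}$. Put
\[
 N(x)=\sum_ix_i,\qquad f(x)=\sum_{j=1}^{N(x)}j^{-1/2},\qquad t_k=\E f.
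\]
Then $\Gamma f\le1$. As $k\to\infty$, we have $t_k\to\infty$ and
\[
 \Pp\{f\le\E f-t_k\}\ge\exp\big[-(1/4+o(1))t_k^2\big].
\]
\end{proposition}

\begin{proof}
If $N(x)=0$, then $\Gamma f(x)=0$. Otherwise exactly $N(x)$ coordinates can lower
$f$, each by $N(x)^{-1/2}$, and $\Gamma f(x)=1$.

The variable $N$ has mean $k$ and variance at most $k$, so $N/k\to1$ in
probability. Since $f\ge2\sqrt{N+1}-2\ge0$, we get $t_k\ge(2-o(1))\sqrt k$. On the
other hand,
\[
 \Pp\{f\le\E f-t_k\}=\Pp\{N=0\}=(1-k^{-2})^{k^3}=e^{-(1+o(1))k}.\qedhere
\]
\end{proof}

\medskip
\noindent\textit{Comparison with the convex distance.}

\begin{proposition}\label{prop:gap}
Split $m^2$ coordinates into blocks $B_1,\ldots,B_m$ of size $m\ge2$, and let
$A=\{\1_{B_1},\ldots,\1_{B_m}\}$. Then $d_T(0,A)\le1$ and
$\rho(0,A)\ge(m-1)/\sqrt m$.
\end{proposition}

\begin{proof}
For $\alpha\ge0$ with $\norm\alpha\le1$,
\[
 \min_k\sum_{i\in B_k}\alpha_i\le\frac1m\sum_i\alpha_i\le1.
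\]
This proves the first bound. For the second, put
\[
 M_k(x)=\sum_{i\in B_k}x_i-\sum_{i\notin B_k}x_i,\qquad
 M=\max_kM_k,\qquad
 g=\frac{m-1-(M-1)_+}{\sqrt m}.
\]
Then $g=0$ on $A$ and $g(0)=(m-1)/\sqrt m$. It remains to check that
$\Gamma g\le1$.

Changing one coordinate changes every $M_k$ by $\pm1$. It can lower $g$ only by
raising some $M_k$ with $M_k(x)=M(x)\ge1$, and $g$ then drops by $m^{-1/2}$. Such
a block $B_k$ is unique, since it contains more than half of the ones of $x$. To
raise $M_k$ we must add a one inside $B_k$ or remove a one outside it. There are
$m-M_k(x)<m$ ways to do so. Hence $\Gamma g(x)\le1$.
\end{proof}

\medskip
\noindent\textit{Additional remarks.}

\begin{remark}
The Hamming cost cannot be dropped from Theorem~\ref{thm:two-cost}, and
$\Gamma f$ cannot be replaced by $Vf$ in Theorem~\ref{thm:main}. Let
$f=-\sum_iX_i$, where the $X_i$ are Bernoulli with mean $1/n$. Then $Vf\le1$, but
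\[
 \liminf_{n\to\infty}\Pp\{f\le\E f-(k-1)\}\ge\frac{e^{-1}}{k!}
\]
for every integer $k\ge1$. This is not a Gaussian tail.
\end{remark}

\begin{remark}
Let $\Phi(x)=(\prod_{i\in S}x_i)_{\abs S=k}$ for $x\in[-1,1]^n$. By
Cauchy--Schwarz,
\[
 \norm{D\Phi(x)h}^2\le k\binom{n-1}{k-1}\norm h^2.
\]
If $F$ is convex and $1$-Lipschitz, then $F\circ\Phi$ is separately convex,
although it need not be convex. For any independent coordinates in $[-1,1]$,
each tail of $F(\Phi(X))$ about its mean is therefore at most
$\exp\big[-t^2/\big(16k\binom{n-1}{k-1}\big)\big]$. This holds for all
$1\le k\le n$ and all $t\ge0$.
\end{remark}

\begin{remark}
The constant $1/4$ is optimal under \eqref{eq:local}. We do not claim that it is
optimal for the smaller class in Theorem~\ref{thm:convex}(1), since the function
in Proposition~\ref{prop:constant} is not $1$-Lipschitz. We also do not
determine the best constant in the second inequality of
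Corollary~\ref{cor:distance}.
\end{remark}

\end{document}
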